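\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{unmthm}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\Re{\operatorname{Re}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\As}{\operatorname{As}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Zero-free regions for quadruple product $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

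\begin{abstract}
Let $\pi_0,\pi_1,\pi_2,\pi_3$ be cuspidal automorphic representations of $\GL(2)$ over a number field. We prove that the degree $16$ function $L(s,\pi_0\times\pi_1\times\pi_2\times\pi_3)$ has a standard zero-free region, with an absolute effective constant, and that a Landau--Siegel zero could only come from a Dedekind zeta function. By the recent zero-free half-plane for Dedekind zeta functions, there is then no such zero. We assume nothing about holomorphy, self-duality or the Ramanujan conjecture. The same result holds in degree $24$, with $\pi_0$ on $\GL(3)$, when $\pi_0$ is not a twist of the symmetric square of another factor. Such results were previously known for two factors, by Ramakrishnan and Wang, and for three, by Thorner and Zhao.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $F$ be a number field, and let $\fF_n=\fF_n(F)$ be the set of unitary cuspidal automorphic representations of $\GL_n(\mathbb{A}_F)$. For $\pi\in\fF_n$, we write $\widetilde\pi$ for the contragredient, $\omega_\pi$ for the central character and $\fC(\pi)$ for the analytic conductor. We write $\pi\sim\pi'$ if $\pi'\cong\pi\otimes\chi$ for some $\chi\in\fF_1$. We call $\pi\in\fF_2$ \emph{nonsolvable} if it is not dihedral, tetrahedral or octahedral, or equivalently if $\Sym^4\pi$ is cuspidal.

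Let $\pi_1,\pi_2,\pi_3\in\fF_2$ and $\pi_0\in\fF_2\cup\fF_3$. The functorial products of Ramakrishnan \cite{Ram00} and of Kim and Shahidi \cite{KS1} allow us to define the quadruple product $L$-function as a Rankin--Selberg convolution,
\[
L(s,\pi_0\times\pi_1\times\pi_2\times\pi_3)=L\bigl(s,(\pi_0\boxtimes\pi_1)\times(\pi_2\boxtimes\pi_3)\bigr).
\]
It has degree $16$ or $24$, and its coefficient at an unramified prime is the product of the four Hecke eigenvalues. It is meromorphic on $\mathbb{C}$ and has no zeros with $\Re(s)\geq1$. To estimate sums of this product over primes, uniformly in the four forms, one needs a zero-free region whose width is the reciprocal of the logarithm of the conductor. The obstacle is a possible exceptional zero, or Landau--Siegel zero.

Such a zero was ruled out for the symmetric square of a non-dihedral form by Goldfeld, Hoffstein and Lieman \cite{GHL}. Hoffstein and Ramakrishnan \cite{HR} and Banks \cite{Banks} ruled it out for all cusp forms on $\GL(2)$ and $\GL(3)$. It is also shown in \cite{HR} that the automorphy of all tensor products would confine exceptional zeros to $\GL(1)$. Without this hypothesis, products have been treated one family at a time. Ramakrishnan and Wang \cite{RW03} dealt with $\GL(2)\times\GL(2)$, and Luo \cite{Luo} with $\GL(2)\times\GL(3)$ apart from the symmetric cube. The strongest result that we know of, which followed \cite{Tho25} and \cite{Zhao}, is due to Thorner and Zhao.

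\begin{unmthm}[{\cite[Theorem 1.3]{TZ}}]
Let $\pi,\pi',\pi''\in\fF_2$ be non-dihedral and pairwise twist-inequivalent, let $\chi\in\fF_1$, and let $\pi_0\in\fF_3$ be a twist of neither $\Sym^2\pi$ nor $\Sym^2\pi'$. Then the $L$-functions of
\begin{gather*}
\Sym^2\pi\times\pi_0,\qquad \Sym^3\pi\times(\Sym^2\pi'\otimes\chi),\qquad \Sym^4\pi\times\pi',\\
\pi\times\pi'\times\pi'',\qquad \pi\times\pi'\times\pi_0,\qquad \pi\times\Sym^2\pi'\times\Sym^2\pi''
\end{gather*}
have no exceptional zero. Under further hypotheses on the symmetric powers of $\pi$ and $\pi'$, neither do those of $\Sym^3\pi\times\pi'$ and $\Sym^4\pi\times(\Sym^2\pi'\otimes\chi)$.
\end{unmthm}

For four general factors that all vary, the best available bound on an exceptional zero has been, to our knowledge, that of Brumley \cite{Brumley}. It keeps the zero away from $1$ by a negative power of the conductor. Ineffective regions of Siegel type for Rankin--Selberg $L$-functions are studied in \cite{HT} and \cite{Tho26}. These also have polynomial width.

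The purpose of this paper is to settle the problem for four factors.

\begin{thm}\label{main-thm}
There is an absolute, effectively computable constant $c>0$ with the following property. Let $\pi_1,\pi_2,\pi_3\in\fF_2$ and $\pi_0\in\fF_2\cup\fF_3$. If $\pi_0\in\fF_3$, assume that $\pi_0\not\sim\Sym^2\pi_i$ for $i=1,2,3$. Let $\fC$ be the product of the four analytic conductors, and consider the region of $s=\beta+it$ with
\begin{equation}\label{region}
\beta\geq1-\frac{c}{\log\bigl(\fC\,(|t|+3)^{[F:\Q]}\bigr)}.
\end{equation}
\begin{enumerate}
\item[(a)] If $\pi_1,\pi_2,\pi_3$ are nonsolvable and $\pi_0$ is not a twist of any of them, then $L(s,\pi_0\times\pi_1\times\pi_2\times\pi_3)$ has no zero in \eqref{region}.
\item[(b)] In every case, if $L(s,\pi_0\times\pi_1\times\pi_2\times\pi_3)$ has a zero $\beta+it$ in \eqref{region}, then $\zeta_K(\beta)=0$ for some finite extension $K/F$.
\end{enumerate}
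\end{thm}

Recent preprints of Cureton and Thorner \cite{CT} and of Liu \cite{Liu} prove that $\zeta_K(s)\neq0$ for $\Re(s)>31/32$, for every number field $K$. We use this only to deduce the following corollary.

\begin{cor}\label{main-cor}
After decreasing $c$ if necessary, none of the $L$-functions in Theorem \ref{main-thm} has a zero in \eqref{region}. In particular, the $L$-function of four arbitrary cuspidal representations of $\GL(2)$ has no Landau--Siegel zero.
\end{cor}

The proof covers some other families as well.

\begin{thm}\label{second-thm}
In each case below, let $\fC$ be the product of the analytic conductors of the representations involved.
\begin{enumerate}
\item[(a)] Let $\pi,\pi',\pi''\in\fF_2$ be nonsolvable and pairwise twist-inequivalent. Let $\pi_0\in\fF_2\cup\fF_3$ be a twist of none of $\pi$, $\pi'$, $\Sym^2\pi$, $\Sym^2\pi'$. Then
\[
L(s,\pi_0\times\Sym^3\pi),\qquad L(s,\pi_0\times\Sym^2\pi\times\pi'),\qquad L(s,\Sym^3\pi\times\pi'\times\pi'')
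\]
have no zero in \eqref{region}.
\item[(b)] For $i=1,2$, let $K_i/F$ be quadratic, let $\pi_i\in\fF_2(K_i)$, and let $\As\pi_i$ be its Asai transfer to $\GL_4(\mathbb{A}_F)$. Then the conclusion of Theorem \ref{main-thm}(b) holds for $L(s,\As\pi_1\times\As\pi_2)$.
\end{enumerate}
\end{thm}

For nonsolvable forms, part (a) allows a general cusp form on $\GL(3)$ in two of the families of \cite{TZ} that required a symmetric square. It also removes their additional hypothesis for $\Sym^3\pi\times\pi'$.

\begin{remark}
We do not treat $L(s,\Sym^3\pi)$ or $L(s,\pi,\Sym^5)$ themselves. These occur as factors of the degree $24$ function when $\pi_0=\Sym^2\pi$ and $\pi_1=\pi_2=\pi_3=\pi$. This is the reason for the hypothesis on $\pi_0\in\fF_3$ in Theorem \ref{main-thm}.
\end{remark}

The papers cited above construct, for each family, an auxiliary Dirichlet series with nonnegative coefficients that would have more zeros than poles near $s=1$. We work with series in which the two counts are equal. Each of them forces an approximate polynomial relation among the Hecke eigenvalues, and we combine several such relations algebraically. Reading positivity as a statement about a measure on the primes goes back to Deligne \cite[\S2.1]{Deligne}. Reading a zero as the closeness of two sequences is the pretentious viewpoint of Granville and Soundararajan \cite{GS}, which Wattanawanichkul \cite{Wat} developed for automorphic $L$-functions. What we add is the elimination between relations that come from different groupings of the same product.

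\subsection{Organization of the paper}
Section \ref{sec:preparation} outlines the method and collects the facts that we need about automorphic $L$-functions. In Section \ref{sec:notation} we introduce a measure on prime powers and rules for computing with approximate identities. Section \ref{sec:positivity} shows that a zero near $1$ produces such an identity, and that one particular identity can never hold. Section \ref{sec:auxiliary} applies this to some auxiliary $L$-functions. The main case, that of three inequivalent nonsolvable forms, is in Section \ref{sec:nonsolvable}. Section \ref{sec:general} treats the remaining cases by base change.

\section{Preparation for the Proof of Theorem \ref{main-thm}}\label{sec:preparation}

\subsection{Relations forced by a zero}\label{sec:outline}

We begin with an informal outline. If $X$ and $Y$ are cuspidal, then the logarithm of
\[
L(s,X\times\widetilde X)\,L(s,Y\times\widetilde Y)\,L(s,X\times Y)\,L(s,\widetilde X\times\widetilde Y)
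\]
has the nonnegative coefficients $|a_X+\overline{a_Y}|^2$ at unramified primes. Suppose that $L(s,X\times Y)$ is entire and has a real zero very close to $1$. The product then has a double pole and a double zero. This is no contradiction, but it shows that $a_X\approx-\overline{a_Y}$ at most primes in a long range.

A quadruple product can be written as $L(s,X\times Y)$ in more than one way. With $a_i=a_{\pi_i}$, two of the groupings give
\[
a_0a_2\approx-\overline{a_1a_3},\qquad a_0a_3\approx-\overline{a_1a_2}.
\]
Eliminating $a_0$, we find that
\[
a_1(|a_2|^2-1)\approx a_1(|a_3|^2-1).
\]
The two sides are the coefficients of distinct cusp forms on $\GL(6)$. These cannot correlate positively, so both sides must be small. That in turn is incompatible with the cuspidality of the symmetric fourth powers. The elimination requires us to multiply approximate relations by unbounded Hecke eigenvalues. This is justified by an eighth moment bound, which also comes from the symmetric fourth power.

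\subsection{Automorphic \texorpdfstring{$L$}{L}-functions: definitions, lifts and explicit formulae}

All implied constants in this paper are absolute and effectively computable. By an isobaric representation we mean an isobaric sum of unitary cuspidal representations, of total degree at most $6$. Its cuspidal constituents are determined by its Satake parameters at almost all places \cite{JS}.

\subsubsection{Definitions}
For $X$ isobaric of degree $n$, with arithmetic conductor of norm $N_X$ and archimedean parameters $\mu_j(v)$, put
\[
\fC(X)=D_F^{\,n}N_X\prod_{v\mid\infty}\prod_{j=1}^n(|\mu_j(v)|+3)^{[F_v:\R]}.
\]
In particular $[F:\Q]\leq\log\fC(X)$. If $X$ is unramified at a finite place $v$ of norm $q_v$, we let $a_X(v,k)$ be the sum of the $k$-th powers of its Satake parameters. Then $a_{\widetilde X}=\overline{a_X}$.

Let $X$ and $Y$ be cuspidal of degree at most $6$. We recall the following facts from \cite{JPSS,MW,Shahidi}; see also \cite[Section 2]{TZ}. The function $L(s,X\times Y)$ has no zeros with $\Re(s)\geq1$. It is entire unless $Y\cong\widetilde X\otimes|\cdot|^{i\tau}$ for some $\tau\in\R$, in which case its only pole is a simple one at $1-i\tau$. It has the usual functional equation, and the logarithm of its analytic conductor is $O(\log(\fC(X)\fC(Y)))$. By \cite{LRS,MS}, its local roots have modulus at most $q_v^{35/37}$, and its archimedean parameters have real part at least $-35/37$.

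Removing the Euler factors in a finite set $S$ therefore changes neither the zeros nor the poles in $\Re(s)>35/37$. We denote the partial function by $L^S$, and pass between $L$ and $L^S$ without comment.

\subsubsection{Functorial lifts}\label{sec:lifts}
For $\pi\in\fF_2$, put
\[
A^1\pi=\pi,\qquad A^2\pi=\Ad\pi=\Sym^2\pi\otimes\omega_\pi^{-1},\qquad A^3\pi=\Sym^3\pi\otimes\omega_\pi^{-1},\qquad A^4\pi=\Sym^4\pi\otimes\omega_\pi^{-2}.
\]
We say that $\pi_0\in\fF_1\cup\fF_2\cup\fF_3$ is \emph{unrelated} to $\pi$ if $\pi_0\not\sim\pi$ and $\pi_0\not\sim\Ad\pi$. We use the following results.

\begin{enumerate}
\item[(F1)] \cite{GJ,KS1,Kim,KS2} Each $A^j\pi$ is isobaric, and all four are cuspidal if $\pi$ is nonsolvable. Otherwise, let $j\in\{2,3,4\}$ be least such that $A^j\pi$ is not cuspidal. Then $A^{j-1}\pi$ is isomorphic to its twist by a character of order $2$ or $3$. If $\pi$ is not dihedral, the degrees of the cuspidal constituents of $A^4\pi$ are $(5)$, $(3,2)$ or $(3,1,1)$.
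\item[(F2)] \cite{Ram00,KS1,RW04} If $\pi_0\in\fF_m$ with $m\leq3$, there is an isobaric $\pi_0\boxtimes\pi$ of degree $2m$ whose $L$-function is $L(s,\pi_0\times\pi)$. It is cuspidal if $\pi$ is nonsolvable and $\pi_0$ is unrelated to $\pi$.
\item[(F3)] \cite{Ram00,Ram14} If $\Ad\pi\cong\Ad\pi'$, then $\pi\sim\pi'$. Every self-dual element of $\fF_3$ with trivial central character is $\Ad\pi$ for some non-dihedral $\pi\in\fF_2$.
\end{enumerate}

These lifts are compatible with the local Langlands correspondence. With the conductor bound for Rankin--Selberg products, it follows that lifting, twisting, and passing to a central character or to a cuspidal constituent increase the logarithm of the product of the conductors by at most a bounded factor (compare \cite[Section 3]{TZ}). None of these operations introduces new ramified places. We note two instances. If $\pi'\cong\pi\otimes\chi$, then $\log\fC(\chi)\ll\log(\fC(\pi)\fC(\pi'))$, since $\chi$ is a constituent of $\pi'\boxtimes\widetilde\pi$. Also, the conductor and the ramification of $A^4\pi$ are controlled by those of $\Ad\pi$, since
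\begin{equation}\label{AdAd}
L(s,\Ad\pi\times(\Ad\pi\otimes\chi))=L(s,\chi)\,L(s,\Ad\pi\otimes\chi)\,L(s,A^4\pi\otimes\chi).
\end{equation}

\subsubsection{The explicit formula and known zero-free regions}
Let $Q\geq3$, and let $S$ be a finite set of finite places with $\prod_{v\in S}q_v\leq Q$. We call an isobaric representation $X$ \emph{admissible} if it is unramified at the finite places outside $S$ and $\log\fC(X)\ll\log Q$.

For admissible cuspidal $X,Y$ and $0<\eta\leq1$, the Hadamard factorization \cite[Theorem 5.6]{IK} gives
\begin{equation}\label{explicit}
\Re\sum_{v\notin S}\sum_{k\geq1}\frac{a_X(v,k)\,a_Y(v,k)\log q_v}{q_v^{k(1+\eta)}}
=\frac{\delta\,\eta}{\eta^2+\tau^2}-\sum_\rho\Re\frac1{1+\eta-\rho}+O(\log Q).
\end{equation}
Here $\delta=1$ if $Y\cong\widetilde X\otimes|\cdot|^{i\tau}$, and $\delta=0$ if there is no such $\tau$. The sum is over the nontrivial zeros of $L(s,X\times Y)$, and its terms are positive. The error term absorbs the gamma factors and the places in $S$, by the bounds on the local parameters recalled above.

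We say that the $L$-functions in a family have \emph{no exceptional zero} if they do not vanish at any real $\beta\geq1-c/\log Q$. Here $Q$ is the product of the analytic conductors of the defining representations, and $c>0$ is absolute and effectively computable. All our families are stable under twisting one factor by $|\cdot|^{it}$, so this is equivalent to a zero-free region of the form \eqref{region}.

\begin{prop}\label{known}
The following have no exceptional zero:
\begin{enumerate}
\item[(a)] $L(s,\chi)$, for $\chi\in\fF_1$ with $\chi^2\neq\one$;
\item[(b)] $L(s,\pi)$, for $\pi\in\fF_2\cup\fF_3$;
\item[(c)] $L(s,A^4\pi\otimes\chi)$, for nonsolvable $\pi\in\fF_2$ and $\chi\in\fF_1$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (a) is classical, and (b) is due to \cite{HR,Banks}. For both in this uniform form, see \cite[Proposition 1.1]{TZ}. Part (c) is \cite[Theorem 1.5]{TZ}, which extends a theorem of \cite{RW03}.
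\end{proof}

\section{Notation and Preliminary Lemmas}\label{sec:notation}

In each argument below, at most four cuspidal representations are given. We let $Q$ be the product of their analytic conductors, and $S$ the set of finite places where one of them ramifies. By Section \ref{sec:lifts}, the representations that we build from them are admissible.

We regard $a_X$ as a function of the pair $(v,k)$, where $v\notin S$ and $k\geq1$. For $\pi\in\fF_2$ we write
\[
a=a_\pi,\qquad u=|a|^2,\qquad b=a_{\Ad\pi},\qquad g=a_{A^3\pi},\qquad h=a_{A^4\pi}.
\]
Primes and subscripts carry over, so that $b'=a_{\Ad\pi'}$ and $a_0=a_{\pi_0}$, for example. For a character $\chi$ we write $\chi$ in place of $a_\chi$. Unitarity gives $\overline a=a\,\overline{\omega_\pi}$, and the Clebsch--Gordan formula gives
\[
b=u-1,\qquad g=a(u-2),\qquad h=b^2-b-1.
\]
Consequently
\begin{equation}\label{identities}
ab=g+a,\qquad h+b=u(b-1),\qquad a\overline g-b=h,\qquad |g|^2=1+bh.
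\end{equation}

Let $0<\eps<1/100$ and $\eta=\eps/\log Q$. For a function $\phi$ of $(v,k)$, define
\[
\E[\phi]=\eta\sum_{v\notin S}\sum_{k\geq1}\frac{\phi(v,k)\log q_v}{q_v^{k(1+\eta)}},\qquad \|\phi\|=\E[|\phi|^2]^{1/2}.
\]
We write $o(1)$ for any quantity that is $O(\eps^\kappa)$ with an absolute, computable $\kappa>0$. A \emph{contradiction} will always be an inequality $1\leq o(1)$. Such an inequality fails once $\eps$ is below an absolute, computable constant.

\begin{lem}\label{upper}
Let $X$ and $Y$ be admissible.
\begin{enumerate}
\item[(a)] We have $\|a_X\|\ll1$, and $\|a_X\|^2\leq1+O(\eps)$ if $X$ is cuspidal. In particular $\E[1]\ll1$.
\item[(b)] If $Y$ is cuspidal, then $\Re\E[a_Xa_Y]\leq O(\eps)$ unless $X$ has a constituent $\widetilde Y\otimes|\cdot|^{i\tau}$ with $|\tau|\leq1$.
\item[(c)] If $\pi\in\fF_2$ is admissible, then $\E[|a|^8]\ll1$.
\item[(d)] If $\pi\in\fF_2$ is admissible and nonsolvable, then $\E[h]=O(\eps)$.
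\end{enumerate}
\end{lem}

\begin{proof}
Multiply \eqref{explicit} by $\eta$ and discard the zeros. The polar term is at most $1$, and it is at most $\eta^2$ if $|\tau|>1$. Summing over the constituents of $X$ gives (a) and (b). Part (c) follows from (a), because $u^4\ll1+h^2$.

For (d), put $\eta_1=1/\log Q$. By Proposition \ref{known}(c), every nontrivial zero $\rho$ of $L(s,A^4\pi)$ satisfies $|1-\rho|\gg\eta_1$. Hence
\[
0<\Re\frac1{1+\eta-\rho}\leq\frac{1+\eta_1-\Re\rho}{|1-\rho|^2}\ll\Re\frac1{1+\eta_1-\rho}.
\]
Now use \eqref{explicit} at $\eta_1$, with $X=A^4\pi$ and $Y=\one$. Its left side is $O(\log Q)$, by the Cauchy--Schwarz inequality and the cases $X=Y=A^4\pi$ and $X=Y=\one$ of the same formula. So the sum over zeros is $O(\log Q)$ at $\eta_1$, and therefore also at $\eta$. Applying \eqref{explicit} at $\eta$ gives (d).
\end{proof}

We call $\phi$ \emph{tame} if $\E[|\phi|^p]\ll1$ for some absolute $p>0$, and \emph{negligible} if $\E[|\phi|^p]=o(1)$ for some absolute $p>0$. We write $\phi\equiv\psi$ if $\phi-\psi$ is negligible. By Lemma \ref{upper}(a), $a_X$ is tame for every admissible $X$.

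\begin{lem}\label{calculus}
\leavevmode
\begin{enumerate}
\item[(a)] Sums and products of tame functions are tame. Congruences may be added, conjugated, and multiplied by tame functions.
\item[(b)] If $\phi\equiv0$ and $\E[|\phi|^{4/3}]\ll1$, then $\E[|\phi|]=o(1)$.
\item[(c)] Let $\phi$ and $\psi$ be fixed polynomials of degree at most $6$ in the functions $a_\pi$ and $\overline{a_\pi}$, for admissible $\pi\in\fF_2$. If $\phi\equiv\psi$, then $\E[\phi]=\E[\psi]+o(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\E[1]\ll1$, H\"older's inequality lets us decrease $p$ in either definition. For a common $p\leq1$ we have
\[
\E[|\phi+\psi|^p]\leq\E[|\phi|^p]+\E[|\psi|^p],\qquad
\E[|\phi\psi|^{p/2}]^2\leq\E[|\phi|^p]\,\E[|\psi|^p].
\]
This proves (a). For (b), take $\theta\in(0,1]$ with $\theta p+\frac43(1-\theta)=1$. Then
\[
\E[|\phi|]\leq\E[|\phi|^p]^{\theta}\,\E[|\phi|^{4/3}]^{1-\theta}=o(1).
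\]
Part (c) follows from (b) and Lemma \ref{upper}(c).
\end{proof}

In part (c), the functions $u,b,g,h$ have degrees $2,2,3,4$. The last lemma of this section distinguishes certain functorial products.

\begin{lem}\label{distinct}
Let $\pi_1,\pi_2,\pi_3\in\fF_2$ be nonsolvable.
\begin{enumerate}
\item[(a)] If $\Ad\pi_1\otimes\chi\cong\Ad\pi_2$, then $\chi=\one$ and $\pi_1\sim\pi_2$.
\item[(b)] If $\pi_2\not\sim\pi_1$ and $\pi_2\not\sim\pi_3$, then $\pi_0\boxtimes\pi_2\not\sim\pi_1\boxtimes\pi_3$ for every $\pi_0\in\fF_2$.
\item[(c)] If $\pi_2\not\sim\pi_3$, then $\Ad\pi_2\boxtimes\pi_1\not\cong(\Ad\pi_3\boxtimes\pi_1)\otimes|\cdot|^{i\tau}$ for every $\tau\in\R$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) For nonsolvable $\pi$, the right side of \eqref{AdAd} has a pole at $s=1$ only if the character is trivial. So $\Ad\pi_1$ has no nontrivial self-twist. Taking contragredients in the hypothesis now gives $\chi^2=\one$, and taking central characters gives $\chi^3=\one$. Hence $\chi=\one$, and (F3) applies.

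(b) For two-dimensional representations $V$ and $W$ we have
\[
\wedge^2(V\otimes W)\cong(\Ad V\oplus\Ad W)\otimes\det V\otimes\det W.
\]
If the two products were twists of each other, then so would be $\Ad\pi_0\boxplus\Ad\pi_2$ and $\Ad\pi_1\boxplus\Ad\pi_3$. Thus $\Ad\pi_2$ would be a twist of $\Ad\pi_1$ or of $\Ad\pi_3$, contrary to (a).

(c) Suppose that there is an isomorphism. Comparing central characters gives $\tau=0$, so $a_1(b_2-b_3)=0$ identically. The numbers $a_1(v,k)$ and $a_1(v,2k)$ cannot both vanish, since the Satake parameters are nonzero. Hence $b_2$ and $b_3$ agree at $(v,k)$ or at $(v,2k)$. We have
\[
b(v,2k)=b(v,k)^2-2b(v,k)=(h-b+1)(v,k).
\]
In either case it follows that $h_2+b_3=h_3+b_2$ at $(v,k)$. Therefore
\[
A^4\pi_2\boxplus\Ad\pi_3\cong A^4\pi_3\boxplus\Ad\pi_2 .
\]
All four summands are cuspidal, so $\Ad\pi_2\cong\Ad\pi_3$. By (F3), this gives $\pi_2\sim\pi_3$, contrary to the hypothesis.
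\end{proof}

\section{A Positivity Argument via Rankin--Selberg Squares}\label{sec:positivity}

From now on, $\beta$ denotes a real number with
\begin{equation}\label{beta}
1-\frac{\eps^2}{\log Q}\leq\beta<1.
\end{equation}
To show that a family has no exceptional zero, it is enough to derive a contradiction from the vanishing of one of its members at $\beta$.

\begin{prop}\label{relation}
Let $X$ and $Y$ be admissible and cuspidal. If $\Re\E[a_Xa_Y]\leq-1+o(1)$, then
\[
\|a_X+\overline{a_Y}\|=o(1),\qquad \|a_X\|=1+o(1),\qquad \|a_Y\|=1+o(1).
\]
In particular $a_X\equiv-\overline{a_Y}$. The hypothesis holds if $L^S(s,X\times Y)$ vanishes at $\beta$ and has no pole on the line $\Re(s)=1$.
\end{prop}

\begin{proof}
We have
\[
0\leq\|a_X+\overline{a_Y}\|^2=\|a_X\|^2+\|a_Y\|^2+2\Re\E[a_Xa_Y].
\]
The three terms on the right are at most $1+o(1)$, $1+o(1)$ and $-2+o(1)$. This gives the three estimates. For the last assertion, keep only the zero $\beta$ in \eqref{explicit}. Since $1-\beta\leq\eps\eta$, we obtain
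\[
\Re\E[a_Xa_Y]\leq-\frac{\eta}{\eta+1-\beta}+O(\eps)\leq-1+O(\eps).\qedhere
\]
\end{proof}

Most of our eliminations will end at the relation that the next proposition excludes.

\begin{prop}\label{forbidden}
Let $\pi,\pi'\in\fF_2$ be admissible and nonsolvable, and possibly equal. The two statements
\[
\E[u]\geq1-o(1)\qquad\text{and}\qquad ub'\equiv0
\]
together lead to a contradiction.
\end{prop}

\begin{proof}
Since $h'=b'^2-b'-1$, we have
\begin{equation}\label{uh}
uh'\equiv-u.
\end{equation}
Lemmas \ref{calculus}(c) and \ref{upper}(d) give
\[
\E[bh']=\E[uh']-\E[h']=-\E[u]+o(1)\leq-1+o(1).
\]
By Proposition \ref{relation}, $\|b+h'\|=o(1)$ and $\|b\|=1+o(1)$. Together with \eqref{uh}, this gives
\begin{equation}\label{ub}
ub\equiv u.
\end{equation}
Hence $h\equiv-b$, by \eqref{identities}. Using first the Cauchy--Schwarz inequality and then Lemma \ref{calculus}(c), we get
\[
\E[hh']=-\E[hb]+o(1)=\E[b^2]+o(1)=1+o(1).
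\]
By Lemma \ref{upper}(b), $A^4\pi\cong A^4\pi'\otimes|\cdot|^{i\tau}$ for some $\tau$. Both $A^4\pi$ and $A^4\pi'$ have trivial central character, so $\tau=0$ and $h=h'$.

Fix $(v,k)$, and write $b=x+1+x^{-1}$ and $b'=y+1+y^{-1}$. Comparing Satake parameters, we have an equality of multisets
\[
\{x^{2},x,x^{-1},x^{-2}\}=\{y^{2},y,y^{-1},y^{-2}\}.
\]
Suppose that $b\neq b'$, so that $y\neq x^{\pm1}$. Then $y=x^{\pm2}$ and $x=y^{\pm2}$, whence $x^3=1$ or $x^5=1$. If $x^3=1$, then $y=x^{\mp1}$, which is excluded. So $x$ is a primitive fifth root of unity, and $h=0$. We conclude that $h(b-b')=0$ identically.

By \eqref{uh}, \eqref{ub} and the hypothesis,
\[
0=uh'(b-b')\equiv-u(b-b')\equiv-u.
\]
Thus $\E[u]=o(1)$, a contradiction.
\end{proof}

We will check the first hypothesis of Proposition \ref{forbidden} as follows. Suppose that $\pi\not\sim\pi'$ are nonsolvable. Since $uu'=u+b'+bb'$, Lemmas \ref{upper}(b) and \ref{distinct}(a) give
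\begin{equation}\label{marginal}
\E[u]\geq\E[uu']-O(\eps).
\end{equation}

\section{Zero-Free Regions for Auxiliary \texorpdfstring{$L$}{L}-functions}\label{sec:auxiliary}

Throughout this section, $\pi,\pi'\in\fF_2$ are nonsolvable with $\pi\not\sim\pi'$. We let $\pi_0\in\fF_m$, with $m\leq3$, be unrelated to $\pi$, and also to $\pi'$ whenever $\pi'$ appears. By (F2) and Lemma \ref{distinct}(a), the representations
\[
\pi_0\boxtimes\pi,\qquad\pi_0\boxtimes\pi',\qquad\pi\boxtimes\pi',\qquad\Ad\pi\boxtimes\pi'
\]
are cuspidal. When we say that a pair $(X,Y)$ gives a relation, we are applying Proposition \ref{relation} to that pair. Recall that the convolution of two cuspidal representations of different degrees is entire.

\subsection{Products of low degree}
The first lemma is essentially known \cite{RW03,Luo,TZ}. We include a proof, since it is now short.

\begin{lem}\label{low}
The functions $L(s,\pi_0\times\pi)$, $L(s,\pi_0\times\Ad\pi)$ and $L(s,\pi_0\times\pi\times\pi')$ are entire and have no exceptional zero.
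\end{lem}

\begin{proof}
The first two are entire because $\pi_0$ is unrelated to $\pi$, and the third because $m\neq4$.

Suppose that $L(\beta,\pi_0\times\pi)=0$. The pair $(\pi_0,\pi)$ gives $a_0\equiv-\overline a$ and $\E[u]=1+o(1)$. The pair $(\pi_0\boxtimes\pi,\one)$ gives $a_0a\equiv-1$. Hence $u\equiv1$ and $ub\equiv0$. This contradicts Proposition \ref{forbidden}.

Suppose that $L(\beta,\pi_0\times\Ad\pi)=0$. By Proposition \ref{known}(b) we may assume that $m\geq2$. The pair $(\pi_0,\Ad\pi)$ gives $\|a_0+b\|=o(1)$ and $\|b\|=1+o(1)$. Since
\[
L^S(s,(\pi_0\boxtimes\pi)\times\widetilde\pi)=L^S(s,\pi_0)\,L^S(s,\pi_0\times\Ad\pi),
\]
the pair $(\pi_0\boxtimes\pi,\widetilde\pi)$ gives $a_0a\equiv-a$. Hence $ub\equiv u$, and $h\equiv-b$ by \eqref{identities}. It follows that
\[
\E[a_0h]=-\E[bh]+o(1)=\E[b^2]+o(1)=1+o(1).
\]
This contradicts Lemma \ref{upper}(b), since $A^4\pi$ is cuspidal of degree $5$.

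Finally, suppose that $L(\beta,\pi_0\times\pi\times\pi')=0$. The pair $(\pi_0,\pi\boxtimes\pi')$ gives $a_0\equiv-\overline{aa'}$. The pair $(\pi_0\boxtimes\pi,\pi')$ gives $a_0a\equiv-\overline{a'}$ and $\E[u']=1+o(1)$. Hence $u'b\equiv0$, which contradicts Proposition \ref{forbidden}.
\end{proof}

\subsection{The function \texorpdfstring{$L(s,\pi_0\times\Ad\pi\times\pi')$}{with an adjoint factor}}

\begin{lem}\label{square}
The function $L(s,\pi_0\times\Ad\pi\times\pi')$ is entire and has no exceptional zero.
\end{lem}

\begin{proof}
It is entire because $m\neq6$. Suppose that it vanishes at $\beta$. The pairs $(\pi_0,\Ad\pi\boxtimes\pi')$ and $(\pi_0\boxtimes\pi',\Ad\pi)$ give
\begin{equation}\label{sq1}
a_0\equiv-b\,\overline{a'},\qquad a_0a'\equiv-b.
\end{equation}
We also have
\[
L^S\bigl(s,(\pi_0\boxtimes\pi)\times(\widetilde\pi\boxtimes\pi')\bigr)=L^S(s,\pi_0\times\Ad\pi\times\pi')\,L^S(s,\pi_0\times\pi'),
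\]
and the last factor is entire. So the pair $(\pi_0\boxtimes\pi,\widetilde\pi\boxtimes\pi')$ gives
\begin{equation}\label{sq2}
a_0a\equiv-a\,\overline{a'},\qquad \E[uu']=1+o(1).
\end{equation}
Substituting the first relation of \eqref{sq1} into the other two, we obtain
\[
bb'\equiv0,\qquad uu'b\equiv uu'.
\]
Multiplying the second of these by $b'$ gives $uu'b'\equiv0$. Therefore
\[
u'b'=uu'b'-u'bb'\equiv0.
\]
By \eqref{marginal} and \eqref{sq2}, $\E[u']\geq1-o(1)$. This contradicts Proposition \ref{forbidden}, applied with both representations equal to $\pi'$.
\end{proof}

\subsection{The function \texorpdfstring{$L(s,\pi_0\times A^3\pi)$}{with a symmetric cube factor}}

\begin{lem}\label{cube}
If $m\in\{2,3\}$, then $L(s,\pi_0\times A^3\pi)$ is entire and has no exceptional zero.
\end{lem}

\begin{proof}
It is entire because $m\neq4$. Suppose that it vanishes at $\beta$. The pair $(\pi_0,A^3\pi)$ gives
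\begin{equation}\label{cu1}
\|a_0+\overline g\|=o(1),\qquad\|a_0\|=1+o(1),\qquad\|g\|=1+o(1).
\end{equation}
By \eqref{identities},
\[
L^S(s,(\pi_0\boxtimes\pi)\times\Ad\pi)=L^S(s,\pi_0\times A^3\pi)\,L^S(s,\pi_0\times\pi).
\]
So the pair $(\pi_0\boxtimes\pi,\Ad\pi)$ gives $a_0a\equiv-b$. Hence $h=a\overline g-b\equiv0$, and
\begin{equation}\label{cu2}
|a_0|^2\equiv|g|^2=1+bh\equiv1.
\end{equation}

First let $m=2$. Then $g_0=a_0(|a_0|^2-2)\equiv-a_0\equiv\overline g$, so Lemma \ref{calculus}(c) gives
\[
\E[g_0g]=\E[|g|^2]+o(1)=1+o(1).
\]
By Lemma \ref{upper}(b), $A^3\pi_0$ is a twist of the contragredient of $A^3\pi$, and so of $A^3\pi$ itself. Taking exterior squares of Satake parameters shows that $A^4\pi_0\boxplus\one$ is a twist of $A^4\pi\boxplus\one$. Hence $A^4\pi_0$ is cuspidal, and $\pi_0$ is nonsolvable. But $\E[u_0]=1+o(1)$ by \eqref{cu1}, and $u_0b_0\equiv0$ by \eqref{cu2}. This contradicts Proposition \ref{forbidden}.

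Now let $m=3$. Since $\overline g\,\omega_\pi=g$, \eqref{cu1} gives $\|a_0\omega_\pi-\overline{a_0}\|=o(1)$. Hence $\E[a_0^2\,\omega_\pi]=1+o(1)$. By Lemma \ref{upper}(b),
\[
\widetilde\pi_0\cong\pi_0\otimes\nu,\qquad\text{where }\nu=\omega_\pi|\cdot|^{i\tau}\text{ and }|\tau|\leq1.
\]
Comparing central characters gives $\omega_{\pi_0}^2\nu^3=\one$. So the admissible character $\chi=\omega_{\pi_0}\nu$ satisfies $\chi^2=\nu^{-1}$ and $\chi^3=\omega_{\pi_0}$. Thus $\pi_0\otimes\chi^{-1}$ is self-dual with trivial central character. By (F3), it equals $\Ad\pi_*$ for some non-dihedral $\pi_*\in\fF_2$.

We need no bound on the conductor of $\pi_*$. The representation $\Ad\pi_*$ is admissible, and therefore so is $A^4\pi_*$, by \eqref{AdAd}. Their coefficients $b_*$ and $h_*$ are real, and satisfy
\[
a_0=\chi b_*,\qquad h_*=b_*^2-b_*-1.
\]
In particular $\E[b_*^4]\ll\E[1+h_*^2]\ll1$. By \eqref{cu2}, the function $b_*(h_*+b_*)=b_*(b_*^2-1)$ is negligible. So Lemma \ref{calculus}(b) gives
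\[
\E[b_*h_*]=-\E[b_*^2]+o(1)=-1+o(1).
\]
Since $\|\chi g+b_*\|=o(1)$ by \eqref{cu1}, we conclude that $\E[\chi h_*g]=1+o(1)$. By (F1), however, $A^4\pi_*\otimes\chi$ has no cuspidal constituent of degree $4$. This contradicts Lemma \ref{upper}(b).
\end{proof}

\section{Proof of Zero-Free Region for Nonsolvable Forms}\label{sec:nonsolvable}

We now carry out the argument outlined in Section \ref{sec:outline}.

\begin{prop}\label{three}
Let $\pi_1,\pi_2,\pi_3\in\fF_2$ be nonsolvable and pairwise twist-inequivalent. Let $\pi_0\in\fF_2\cup\fF_3$ be unrelated to $\pi_2$ and to $\pi_3$. Then $L(s,\pi_0\times\pi_1\times\pi_2\times\pi_3)$ has no exceptional zero.
\end{prop}

\begin{proof}
The partial $L$-function can be written in the two forms
\[
L^S\bigl(s,(\pi_0\boxtimes\pi_2)\times(\pi_1\boxtimes\pi_3)\bigr)=L^S\bigl(s,(\pi_0\boxtimes\pi_3)\times(\pi_1\boxtimes\pi_2)\bigr).
\]
All four functorial products here are cuspidal, by (F2). There is no pole on the line $\Re(s)=1$. For $\pi_0\in\fF_3$, this is because $6\neq4$. For $\pi_0\in\fF_2$, it follows from Lemma \ref{distinct}(b), since $\pi_1\boxtimes\pi_3$ is a twist of its contragredient.

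Suppose that the function vanishes at $\beta$. Applying Proposition \ref{relation} to each of the two forms, we get
\[
a_0a_2\equiv-\overline{a_1a_3},\qquad a_0a_3\equiv-\overline{a_1a_2},\qquad\E[u_1u_2]=1+o(1).
\]
Multiply the first relation by $a_1a_3$ and the second by $a_1a_2$. The left sides become equal, so $u_1u_3\equiv u_1u_2$. Equivalently, $u_1b_3\equiv u_1b_2$. Multiplying by $b_2$ gives
\begin{equation}\label{key}
u_1b_2^2\equiv u_1b_2b_3.
\end{equation}

Put $X=\Ad\pi_2\boxtimes\pi_1$ and $Y=\Ad\pi_3\boxtimes\pi_1$. These are cuspidal, by (F2) and Lemma \ref{distinct}(a). The two sides of \eqref{key} are $|a_X|^2$ and $a_X\overline{a_Y}$, and both have degree $6$. Lemmas \ref{calculus}(c), \ref{distinct}(c) and \ref{upper}(b) therefore give
\[
\|a_1b_2\|^2=\E[a_X\,a_{\widetilde Y}]+o(1)\leq o(1).
\]
Hence $u_1b_2\equiv0$. On the other hand, $\E[u_1]\geq1-o(1)$ by \eqref{marginal}. This contradicts Proposition \ref{forbidden}.
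\end{proof}

\begin{proof}[Proof of Theorem \ref{main-thm}(a)]
We have $\fC(\pi_0\otimes|\cdot|^{it})\leq\fC(\pi_0)(|t|+3)^{3[F:\Q]}$, so it suffices to show that there is no exceptional zero. By hypothesis, $\pi_0$ is unrelated to each of $\pi_1,\pi_2,\pi_3$. If these three are pairwise twist-inequivalent, we apply Proposition \ref{three}.

Otherwise, move the twisting characters into $\pi_0$. By Section \ref{sec:lifts}, this changes $\log Q$ by at most a bounded factor. After reordering, $(\pi_1,\pi_2,\pi_3)$ is then $(\pi,\pi,\pi')$ with $\pi\not\sim\pi'$, or $(\pi,\pi,\pi)$. With $\pi_0'=\pi_0\otimes\omega_\pi$, the partial $L$-function is respectively
\[
L^S(s,\pi_0'\times\Ad\pi\times\pi')\,L^S(s,\pi_0'\times\pi')
\qquad\text{or}\qquad
L^S(s,\pi_0'\times A^3\pi)\,L^S(s,\pi_0'\times\pi)^2 .
\]
Lemmas \ref{low}, \ref{square} and \ref{cube} cover all of these factors.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second-thm}(a)]
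The first two functions are those of Lemmas \ref{cube} and \ref{square}, with $\pi_0$ twisted by $\omega_\pi$. For the third, note that
\[
L^S(s,\Sym^2\pi\times\pi\times\pi'\times\pi'')=L^S(s,\Sym^3\pi\times\pi'\times\pi'')\,L^S(s,(\pi\otimes\omega_\pi)\times\pi'\times\pi'').
\]
The last factor is entire. By Lemma \ref{distinct}(a), $\Sym^2\pi$ is unrelated to $\pi'$ and $\pi''$. So Proposition \ref{three} applies to the left side.
\end{proof}

\section{Proof of Zero-Free Region in the Remaining Cases}\label{sec:general}

Let $K/F$ be cyclic of degree $\ell\in\{2,3\}$, cut out by $\psi\in\fF_1$. We recall some properties of the base change $X\mapsto X_K$ from \cite[Chapter 3]{AC}. A cuspidal $X$ stays cuspidal unless $X\cong X\otimes\psi$. In that case $\ell$ divides the degree of $X$, and $X_K$ has $\ell$ constituents. Two cuspidal representations with the same cuspidal base change are twists of each other. We also have
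\begin{equation}\label{bc}
L^S(s,X_K\times Y_K)=\prod_{i=0}^{\ell-1}L^S(s,X\times(Y\otimes\psi^i)),\qquad
\log\fC(X_K)\ll\log\bigl(\fC(X)\fC(\psi)\bigr).
\end{equation}
Each factor of the product is holomorphic in $35/37<\Re(s)<1$. So zeros in this strip persist under base change.

\begin{lem}\label{persist}
Let $K/F$ be as above, and let $\pi\in\fF_2$ be nonsolvable. Then $\pi_K$ is nonsolvable. If $\pi_0\in\fF_3$ is unrelated to $\pi$, then $(\pi_0)_K$ is either a sum of three characters, or cuspidal and unrelated to $\pi_K$.
\end{lem}

\begin{proof}
Since $\ell\nmid5$, the representation $A^4(\pi_K)=(A^4\pi)_K$ is cuspidal. This proves the first claim. If $(\pi_0)_K$ is not cuspidal, then $\ell=3$ and it is a sum of three characters.

Suppose that $(\pi_0)_K\cong\Ad\pi_K\otimes\xi$, and let $\theta$ generate the Galois group. Then $\xi^\theta\xi^{-1}$ is a self-twist of $\Ad\pi_K$, so it is trivial by Lemma \ref{distinct}(a). Hence $\xi$ is the base change of some $\xi_0\in\fF_1(F)$. Now $\pi_0$ and $\Ad\pi\otimes\xi_0$ have the same cuspidal base change. So $\pi_0\sim\Ad\pi$, contrary to the hypothesis.
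\end{proof}

\begin{prop}\label{few}
The conclusion of Theorem \ref{main-thm}(b) holds if at most two of the factors of degree $2$ are nonsolvable. In this case, the other factors of degree $2$ may also be isobaric sums of two characters.
\end{prop}

\begin{proof}
After twisting $\pi_0$, we may assume that the zero is a real number $\beta<1$. Let $Q$ be the product of the four conductors.

Let $\pi$ be a factor of degree $2$ that is cuspidal but not nonsolvable. Take $j$ as in (F1), and let $\psi$ be a self-twist of $A^{j-1}\pi$ of order $2$ or $3$. Then $\psi$ is unramified wherever $\pi$ is. The conductor exponent of a character of prime order $\ell$ is at most $1$ at $v\nmid\ell$, and at most $1+2e_v$ at $v\mid\ell$, where $e_v$ is the absolute ramification index. Hence $N_\psi\leq9^{[F:\Q]}N_\pi$, and $\log\fC(\psi)\ll\log Q$.

Pass to the extension cut out by $\psi$. There $A^{j-1}\pi$ is no longer cuspidal, so the least index of a noncuspidal lift of $\pi$ has dropped. It has not increased for any other factor. After at most twelve such steps, we reach a field $E$ over which every factor of degree $2$ is nonsolvable or a sum of two characters. By \eqref{bc}, the quadruple product over $E$ vanishes at $\beta$, and $\log Q$ has grown by at most a bounded factor.

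We now expand the isobaric sums. If two nonsolvable factors are twist-equivalent over $E$, we also split their product, which is a twist of $\one\boxplus\Ad\pi$. By Lemma \ref{persist}, the partial $L$-function over $E$ becomes a product of functions of the forms
\[
L^S(s,\pi_0'),\qquad L^S(s,\pi_0'\times\pi),\qquad L^S(s,\pi_0'\times\Ad\pi),\qquad L^S(s,\pi_0'\times\pi\times\pi').
\]
Here $\pi\not\sim\pi'$ are nonsolvable, $\pi_0'\in\fF_1(E)\cup\fF_3(E)$ is unrelated to them, and all conductors are $Q^{O(1)}$.

One of these functions vanishes at $\beta$. The constants in Lemma \ref{low} and Proposition \ref{known} do not depend on the field. So if $c$ is small enough, that function must be $L^S(s,\chi)$ with $\chi\in\fF_1(E)$ and $\chi^2=\one$. Then $\zeta_K(\beta)=0$, where $K$ is the extension of $E$ of degree at most $2$ cut out by $\chi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-thm}(b)]
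By Proposition \ref{few}, we may assume that at least three factors of degree $2$ are nonsolvable. If $\pi_0\in\fF_3$, part (a) applies.

Let $\pi_0\in\fF_2$. The partial $L$-function is then symmetric in the four factors. If exactly one of them is not nonsolvable, we call it $\pi_0$, and part (a) applies. Part (a) also applies if all four are nonsolvable and one of them is not a twist of any other.

In the remaining case, the four factors form two pairs of twist-equivalent nonsolvable representations. After twisting to make the zero real, the partial $L$-function has the form
\[
L^S(s,\chi)\,L^S(s,\Ad\pi\otimes\chi)\,L^S(s,\Ad\pi'\otimes\chi)\,L^S(s,(\Ad\pi'\otimes\chi)\times\Ad\pi),
\]
with $\pi$ and $\pi'$ nonsolvable. The two middle factors have no exceptional zero, by Proposition \ref{known}(b). If $\pi\not\sim\pi'$, neither has the last factor, by Lemmas \ref{distinct}(a) and \ref{low}. If $\pi\sim\pi'$, we split the last factor by \eqref{AdAd} and use Proposition \ref{known}(b) and (c). In both cases $L(\beta,\chi)=0$. By Proposition \ref{known}(a), $\chi^2=\one$. So $\zeta_K(\beta)=0$ for the field $K$ cut out by $\chi$.
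\end{proof}

\begin{proof}[Proof of Theorem \ref{second-thm}(b)]
Let $\theta_i$ be the nontrivial automorphism of $K_i/F$. The Asai transfer is isobaric, and its base change to $K_i$ is $\pi_i\boxtimes\pi_i^{\theta_i}$ \cite{Ram02,Kri}. Put $E=K_1K_2$. By \eqref{bc}, a zero of $L(s,\As\pi_1\times\As\pi_2)$ in \eqref{region} is a zero of
\[
L\bigl(s,(\pi_1)_E\times(\pi_1^{\theta_1})_E\times(\pi_2)_E\times(\pi_2^{\theta_2})_E\bigr).
\]
The four factors have conductors $\fC^{O(1)}$. If they are all cuspidal, we apply Theorem \ref{main-thm}(b) over $E$. If not, then $\pi_i$ and $\pi_i^{\theta_i}$ are dihedral for some $i$, and we apply Proposition \ref{few}.
\end{proof}

\end{document}
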